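# Chaotic sections of generic triply periodic surfaces: a proof of the Novikov–Maltsev conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the chaotic directions in Novikov's problem have Hausdorff dimension at most $1-\eta$ for a generic triply periodic surface, and at most $2-\eta$ for all level surfaces of a generic function taken together. The constant $\eta>0$ does not depend on the genus. For a generic centrally symmetric function, with level surfaces of any genus, the chaotic directions have measure zero. We also show that thin interval identification systems of any order have positive Hausdorff codimension among balanced systems.

## 1. Introduction

Let $f$ be a smooth function on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, let $M=\{f=0\}$, and let $H\in\mathbb R^3\setminus\{0\}$. A *leaf* is a nonconstant trajectory of $X=H\times\nabla f$ on $M$. Lifted to $\mathbb R^3$, the leaves make up the sections of a triply periodic surface by the planes orthogonal to $H$. They are the semiclassical electron orbits on the Fermi surface $M$ in the magnetic field $H$. Novikov [N] asked for their asymptotic behaviour.

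We call $(f,H)$ *chaotic* if some lifted leaf has unbounded distance from every rational plane. This includes the examples of both Tsarev and Dynnikov [D1]. If $H$ is irrational and the pair is not chaotic, every leaf lies in a straight strip.

The following conjecture goes back to Maltsev and Novikov [MN]. We take its form from [DN, Conjecture 2].

> (i) For a generic surface, the set of chaotic directions has Hausdorff dimension less than $1$.
>
> (ii) For a generic one-parameter family of surfaces, it has Hausdorff dimension less than $2$.

The main case of (ii) is the family of all level surfaces of one function.

### Previous results

- After Zorich's work on nearly rational directions [Z], Dynnikov [D1, D2] proved that chaos has codimension at least one; see also De Leo [DL]. This gives neither strict inequality. In (ii) it does not even give measure zero.
- For the polyhedron $\{4,6|4\}$, De Leo and Dynnikov [DD] proved that the chaotic set has measure zero. Avila, Hubert and Skripchenko [AHS] proved that its dimension is less than $2$.
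- Measure zero is known for generic even functions all of whose level surfaces have genus at most three; see [DMN, Theorem 2.8] and [DHMPS]. This is the setting of the symmetric interval identification systems of order three studied by Skripchenko [S], following [D3].

### New results

Let $\mathcal F$ be either $C^\infty(\mathbb T^3)$ or its subspace of even functions. Let $e_1,e_2,\dots$ be the real trigonometric monomials in $\mathcal F$. A property holds for *generic* $\varphi\in\mathcal F$ if both of the following are true:

- it holds on a residual set;
- it holds almost surely for every random series $\sum a_ne_n$ that converges in $\mathcal F$ and has independent coefficients with densities.

Fix any smooth family $F_z\in\mathcal F$, $z\in\mathbb R^d$, $d\ge0$, and put
$$E(\varphi)=\{(z,H)\in\mathbb R^d\times S^2:\ (F_z+\varphi,H)\text{ is chaotic}\}.$$

**Theorem 1.** There is an absolute constant $\eta\in(0,1)$ such that $\dim_H E(\varphi)\le d+1-\eta$ for generic $\varphi\in C^\infty(\mathbb T^3)$.

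The cases $d=0$ and $d=1$ give (i) and (ii). Taking $F_z=-z$ shows that the directions chaotic for some level of a generic function have dimension at most $2-\eta$.

**Theorem 2.** If all $F_z$ are even, then $\mathcal H^{d+1}(E(\varphi))=0$ for generic even $\varphi$. In particular, the directions chaotic for some level of a generic even function have zero area.

An interval identification system of order $n$ consists of $n$ translations $[a_i,b_i]\to[c_i,d_i]$ between subintervals of $[A,B]$. It is *balanced* if $A,B$ are the extreme endpoints and $\sum(b_i-a_i)=B-A$. It is *thin* if it is equivalent to systems with arbitrarily small support [S]. We use only the consequence that arbitrarily short intervals meet every orbit.

**Theorem 3.** For every $n\ge3$, the thin systems have Hausdorff codimension at least $\eta$ in the space of balanced systems of order $n$.

We do not show that the generic sets are open, and we prove no lower bounds on dimension. In Theorem 2 we obtain measure zero rather than a dimension gap. The loss comes only from centrally symmetric components of genus $3$ and $4$.

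### Method

Theorem 1 needs no induction algorithm. We fix $H$ and move the heights of four saddles. Dynnikov's Euler characteristic identity bounds the total width of closed leaves from below by a linear function of these heights. A counting lemma then produces closed leaves at every scale inside the hyperplane where that function vanishes. Theorem 2 needs a second argument, in which $H$ varies as well.

## 2. A counting lemma

A *box* is a product of four intervals in $\mathbb R^4$. For $s\in\mathbb R^4$ write $|s|=\sum|s_i|$. Given a measure $m$ on boxes, let $N(s)=m\{B:s\in B\}$. We use the condition
$$m\{B:\ s\in B,\ s'\notin B\}\le 2|s-s'|.\tag{1}$$

**Lemma 4.** There is an absolute constant $c_0>0$ with the following property. If (1) and the inequality $N(s)\ge1-|s|$ hold on $[0,2]^4$, then $N\ge c_0$ somewhere on $\Delta=\{s\ge0:|s|=1\}$.

*Proof.* Otherwise there is a sequence of such measures with $\sup_\Delta N\to0$. All limits below refer to this sequence. By (1), $N$ is uniformly bounded.

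Fix $s\ge0$ with $n=1-|s|>0$. For $B\ni s$ put
$$\tau_i(B)=\sup\{u\in[0,1]:s+u\mathbf e_i\in B\},$$
where $\mathbf e_i$ is the $i$th coordinate vector. Integrate over the boxes containing $s$. From (1) and $N(s)\ge n$ we get
$$\int\min(\tau_i,n/2)\,dm\ \ge\int_0^{n/2}(N(s)-2u)\,du\ \ge\ \frac{nN(s)}4.\tag{2}$$

Fix $a>0$. Rounding the $\tau_i$ down to a fine grid shows that every box with $\sum\tau_i>n+a$ contains a point of a fixed finite subset of $\Delta$. These boxes have mass $o(1)$. Since $a$ is arbitrary, $\int\sum\tau_i\,dm\le nN(s)+o(1)$. Subtracting the four inequalities (2) gives
$$\int(\tau_1-n/2)^+\,dm\to0.\tag{3}$$

Now take the base point $0$. Consider a box $B\ni0$ with
$$2\tau_1+\tau_2+\tau_3+\tau_4>1+a.$$
Use a grid of mesh $1/J\le a/6$. The box contains a grid point $s=(0,s_2,s_3,s_4)\ge0$ with $s_i\ge\tau_i-1/J$ for $i=2,3,4$.

If $|s|\ge1$, then $B$ contains a grid point of $\Delta$. Otherwise $\tau_1>(1-|s|)/2+a/4$. As $B$ is a product, $\tau_1$ is the same at $s$ as at $0$. Applying (3) at the finitely many grid points, we see that all these boxes have total mass $o(1)$. Hence
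$$\int(2\tau_1+\tau_2+\tau_3+\tau_4)\,dm\le N(0)+o(1).$$
By (2) the left side is at least $\frac54N(0)$. This contradicts $N(0)\ge1$. ∎

**Proposition 5.** Let $\theta=(y,t)$, with $t\in\mathbb R^4$, range over an open ball. Let $\chi=t_1+\dots+t_4+\ell(y)$ with $\ell$ linear. Suppose that a function $N(\theta)$ has the following properties.

(a) For each $y$, the function $N(y,\cdot)$ comes from a measure on boxes satisfying (1).

(b) $N\ge\chi$.

(c) $N(\theta)\le C\operatorname{dist}(\theta,\{N=0\})^{1/2}$ for almost every $\theta\in\ker\chi$.

Then $\{N=0\}\cap\ker\chi$ has Hausdorff codimension at least $\eta$ in $\ker\chi$, where $\eta\in(0,1)$ is absolute.

*Proof.* Use the coordinates $(y,t_1,t_2,t_3)$ on $\ker\chi$ and fix $y$. Take a small cube of side $\rho$ in the last three coordinates. Let $t^0$ lie over its upper corner and satisfy $\chi(y,t^0)=\rho$.

Substitute $t=t^0-\rho s$ and divide the measure by $\rho$. Lemma 4 gives a point of the cube where $N\ge c_0\rho$.

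In these coordinates $N$ is $12$-Lipschitz for the sup norm. Fix an integer $J\ge24/c_0$ and divide the cube into $J^3$ equal subcubes. On one of them $N\ge c_0\rho/2$. Repeat the argument in each of the others, and then integrate in $y$. Locally in $\ker\chi$ this gives
$$\operatorname{vol}\{N<\delta\}=O(\delta^{2\eta}),\qquad 2\eta=-\frac{\log(1-J^{-3})}{\log J}.$$
By (c), the $u$-neighbourhood of $\{N=0\}\cap\ker\chi$ in $\ker\chi$ locally has volume $O(u^\eta)$. The dimension bound follows. ∎

*Proof of Theorem 3.* The balanced systems in which $A$ or $B$ is attained twice have codimension one, so we discard them. Near any other system, let $A,B$ denote the extreme endpoints and put
$$\chi=B-A-\sum(b_i-a_i),\qquad N=\int_A^B\frac{dx}{\#\operatorname{orbit}(x)}.$$
Thin systems have $N=0$. Levitt's cost inequality [L] states that $\sum(b_i-a_i)\ge B-A-N$. This is (b).

Fix the translation lengths. At least $2n-2\ge4$ of the parameters $a_i,-b_i$ do not affect $A$ or $B$. Take four of them as $t$. A given finite labelled graph with vertices in $[A,B]$ is a full orbit for a box of values of $t$. Measure such graphs by the position of their leftmost vertex. Changing one $t_i$ by $u$ affects only the orbits that meet two intervals of length $|u|$. This proves (a).

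For (c), we may assume that the translation lengths are rationally independent. Cycles in orbits then remain cycles under perturbation. The finite orbits form at most $4n$ parallel families, since each family ends when one of its points reaches an endpoint. So some family has width $w\ge N/(4n)$. Its orbits have $O(1/w)$ points, and a perturbation of size $u$ moves these points by $O(u/w)$. The middle third of the family therefore survives when $u\le cw^2$. This proves (c), and Proposition 5 applies. ∎

## 3. The structure of a chaotic pair

Write $\sigma(x)=-x$. The *even case* is the one in which $\mathcal F$ consists of even functions.

### Transversality

Call a set of pairs $(f,H)$ *$\kappa$-small* if, for generic $\varphi$, the set of $(z,H)\in\mathbb R^d\times\mathbb R^3$ for which it contains $(F_z+\varphi,H)$ is $\mathcal H^{d+3-\kappa}$-null. Countable unions of $\kappa$-small sets are $\kappa$-small.

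Chaos is invariant under scaling of $H$. So Theorem 1 follows if the chaotic set is $\kappa$-small for every $\kappa<1+\eta$. Theorem 2 follows if it is $1$-small in the even case.

**Lemma 6.** Let $\Psi(f,H,y)\in\mathbb R^m$ be a smooth submersion on an open subset of $\mathcal F\times\mathbb R^3\times\mathbb R^l$. Let $Z$ be a countable union of compact sets with $\mathcal H^{m-l-\kappa}(Z)=0$, where $\kappa\le2$. Then the projection of $\Psi^{-1}(Z)$ to the space of pairs is $\kappa$-small.

*Proof.* We may assume that $Z$ is compact. We may also restrict $\varphi$ to a small closed neighbourhood and $(z,H,y)$ to a small compact one.

Trigonometric polynomials are dense. Hence $\Psi(F_z+\varphi,H,y)$ is a submersion in $z,H,y$ and finitely many Fourier coefficients of $\varphi$. With the other coefficients fixed, the preimage of $Z$ is locally the product of $Z$ and a cube. Eilenberg's slicing inequality [M, Theorem 7.7] and Fubini's theorem give the almost sure statement.

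The set of $\varphi$ whose compact slice has Hausdorff content at least $1/j$ is closed. It has probability zero for a random series with full support, so it is nowhere dense. ∎

### Critical points

A *critical point* is a zero of $X$ on $M$. Lift each critical point $x_i$ to $\mathbb R^3$ and define its *height* $h_i=\langle H,x_i\rangle$. Let $\Pi$ be the plane through $x_i$ orthogonal to $H$. We call $x_i$:

- *ordinary* if $\nabla f\ne0$ and $f|_\Pi$ has nondegenerate Hessian, so that $x_i$ is a saddle or a centre;
- a *fold* if $\nabla f\ne0$ and $f|_\Pi$ has the local form $\pm y^2+x^3$;
- a *node* if $\nabla f=0$ and both $f$ and $f|_\Pi$ have nondegenerate Hessians.

At an ordinary point write $\nabla f=\lambda_iH$ and $\epsilon_i=\operatorname{sign}\lambda_i$. Differentiating the equation of $M$ gives
$$\frac{d}{du}\Big|_{u=0}h_i(f-u\psi,H)=\frac{\psi(x_i)}{\lambda_i}.\tag{4}$$

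In the even case, ordinary points come in pairs of distinct points $x_i,\sigma x_i$. We use opposite lifts, so the heights and the signs $\epsilon_i$ in a pair are opposite. We regard the two heights as one variable. With this convention, (4) shows that the heights of ordinary points can be varied independently.

A *relation* is an equality $\sum m_ih_i=\langle H,v\rangle$ with $m_i\in\mathbb Z$ and $v\in\mathbb Z^3$, not all zero. We call $(f,H)$ *tame* if one of the following holds.

(T1) All critical points are ordinary, and any two relations are proportional.

(T2) Exactly one critical point is not ordinary (up to $\sigma$ in the even case), and it is a fold or a node. The coordinates of $H$ are rationally independent, and no relation involves an ordinary point.

A fold, a node and a relation each impose one condition. Any worse critical point imposes at least two. Jets of $f$ at distinct points can be prescribed independently, subject only to the symmetry in the even case.

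Together with (4), this shows that the non-tame pairs are covered by countably many sets as in Lemma 6, with $Z=\{0\}$ and $m\ge l+2$. Here $y$ records the positions of the critical points involved. So the non-tame pairs are $\kappa$-small for all $\kappa<2$. In the rest of this section the pair is tame.

### The foliation

At a conical node, separate the two halves of the cone. Discard isolated nodes. Then $M$ is a topological surface, foliated by $\omega=\langle H,dx\rangle|_M$. A fold or a half-node has at most two separatrices.

A *connection* is a leaf that tends to critical points in both directions. The critical points and the connections form a finite graph $G$. By the standard decomposition theorem [KH, §14.6], each component $U$ of $M\setminus G$ is either filled with closed leaves or *minimal*. In a minimal component, every half-leaf not tending to a critical point is dense.

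Suppose that $U$ has genus $g$ and contains $p_j$ separatrices at its $j$th end. The Euler–Poincaré formula gives
$$2g-2=\sum_j\Big(\frac{p_j}{2}-1\Big).\tag{5}$$
The *rank* of $U$ is the rank of $H_1(U)\to H_1(\mathbb T^3)$. If it is less than $3$, some nonzero integer linear form is bounded on each component of the lift of $U$. So a chaotic pair has a minimal component of rank $3$.

The next two lemmas are versions of results of Dynnikov [D1, D2]. We prove them in the form we need.

**Lemma 7.** Let $G'\subset G$ be a subgraph containing all the vertices, and let $W$ be a component of $M\setminus G'$. Consider the leaves in $W$ that lift to closed plane curves. Let $N_+$ and $N_-$ be the total $|\omega|$-widths of those with each of the two orientations. With a suitable sign convention,
$$N_+-N_-=\sum_{x_i\in\overline W}m_ih_i+\langle H,v\rangle,\qquad m_i\in\mathbb Z,\quad v\in\mathbb Z^3.$$
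If $x_i\in\overline W$ is a saddle isolated in $G'$, then $m_i=\epsilon_i$. The coefficients are constant under small deformations in which $G'$ persists.

*Proof.* Orient $M$ by $\nabla f$. The finite area form $\mu=dA/|\nabla f|$ satisfies $\iota_X\mu=\omega$, so the flow preserves it. Let $\alpha$ be the angle of $X$ in $H^\perp$. Then $d\alpha\wedge\omega=(X\alpha)\mu$ and $|X\alpha|\le\|DX\|_\infty$. The closed plane leaves contribute $\pm2\pi(N_+-N_-)$ to $\int_Wd\alpha\wedge\omega$.

We claim that the other leaves contribute zero. A plane section is a locally finite graph. So almost every other leaf lifts to a simple curve $x(t)$ that goes to infinity in both directions.

By Hopf's secant argument, the total turning of this curve over $[0,T]$ is the sum of two angles. They are the changes in argument of $x(t)-x(0)$ and of $x(T)-x(t)$. The speed is bounded, so the first is $o(T)$ for fixed $x(0)$, and the second is $o(T)$ for fixed $x(T)$. By invariance of $\mu$, the time averages of $X\alpha$ tend to zero in measure. They are uniformly bounded, and the claim follows.

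Near $G'$ write $\omega=du$ with $u|_{G'}=0$. The form $u\,d\alpha$ is bounded near ordinary points, folds and nodes. Let $\beta$ be a cutoff equal to $1$ near $G'$. By Stokes' theorem, we may replace $\omega$ in the integral by $\omega-d(\beta u)$, which has compact support in $W$. Therefore
$$\frac1{2\pi}\int_Wd\alpha\wedge\omega=\int_\Gamma\omega,$$
where $\Gamma$ is an integer cycle relative to $G'$ that is dual to $[d\alpha/2\pi]\in H^1(W;\mathbb Z)$.

Slide the endpoints of $\Gamma$ along $G'$ to critical points. This gives the stated formula. At an isolated saddle, the multiplicity of $\partial\Gamma$ is, up to a common sign, the degree of $\alpha$ around that saddle. This degree is $-\epsilon_i$. Finally, the integer class of $\Gamma$ is locally constant. ∎

Suppose that the boundary curves of a minimal component $U$ are null-homologous in $\mathbb T^3$. Each lifts to a closed plane curve. This curve contracts within its union with its bounded complementary regions. Capping $U$ with these planar discs gives a map $\Sigma(U)$ of a closed surface of genus $g$ into $\mathbb T^3$.

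**Lemma 8.** If such a component has rank $3$, then $g\ge3$.

*Proof.* The lifted leaves of $U$ are unbounded and miss $G$, so they miss the caps. Any loop in $U$, pushed slightly off $M$, is therefore disjoint from $\Sigma(U)$. These loops span $H_1(\mathbb T^3;\mathbb R)$, so $[\Sigma(U)]=0$. Thus $H^1(\mathbb T^3;\mathbb R)$ pulls back injectively to an isotropic subspace of the cohomology of the closed surface. Hence $g\ge3$. ∎

**Proposition 9.** A tame chaotic pair satisfies (T1), and the coordinates of $H$ are rationally independent. There is a minimal component $U$ of rank $3$ and genus $g\ge3$. Each of its ends is at one of the following components of $G$:

1. an isolated saddle;
2. a saddle with one loop;
3. two saddles joined by one connection.

Type 3 occurs only in the even case, with $\sigma U=U$ and $g=3$. All connections other than those of type 3 are loops.

*Proof.* Take a minimal component $U$ of rank $3$. We first show that all cycles of $G$ are null-homologous in $\mathbb T^3$. This is clear if the coordinates of $H$ are independent.

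Otherwise (T1) holds, the only relation has the form $\langle H,v\rangle=0$, and all connections are loops. A loop of class $e\ne0$ borders a cylinder of closed leaves of class $e$. The group $\langle H,\mathbb Z^3\rangle$ is dense, so lifts of these leaves cut every plane into strips parallel to $e$. This contradicts chaos.

By Lemma 8, the sum in (5) is at least $4$. The components of $G$ contribute to it as follows.

- A component without ordinary saddles contributes at most $0$.
- A component whose only vertex is a saddle contributes $1$ if it is an isolated saddle adjacent to $U$, and at most $0$ otherwise.
- By tameness, any other component has exactly two vertices, both saddles, and occurs only under (T1). It is unique, up to $\sigma$ in the even case. It contributes at most $2$, with equality only for type 3.

Suppose that $U$ has an end of type 1. Lemma 7 gives a relation involving that saddle. So (T1) holds, and every relation involves that saddle. Hence $H$ has independent coordinates, and no connection joins distinct saddles.

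Otherwise $U$ has two ends of type 3, exchanged by $\sigma$. Then $g=3$ and $\sigma U=U$. The only relation is the one given by these connections, so again $H$ has independent coordinates.

In both cases the remaining ends have type 2, because an end without separatrices is surrounded by closed leaves. ∎

## 4. The local model and the proof of Theorem 1

Fix a tame chaotic pair and a component $U$ as in Proposition 9. Let $W$ be the union of $U$ and the open connections of type 3. Call the saddles of types 1 and 3 *active*. By (5), there are $k=2g-2$ of them.

In the even case with $\sigma U=U$, divide the active saddles into $r=g-1$ symmetric pairs. Otherwise divide them into $r=k$ singletons. Put
$$t_j=\sum_{i\in\text{group }j}\epsilon_ih_i,\qquad \theta=(H,t_1,\dots,t_r)\in V=\mathbb R^{3+r}.$$
By (4), the map $(f,H)\mapsto\theta$ is a submersion.

Choose a finite union $I\subset W$ of disjoint transversal arcs that crosses the connections of type 3. Parametrize each arc by height. We use two choices of endpoints.

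(A) The endpoints lie on distinct leaves that are not separatrices. They keep their heights under perturbation.

(B) The endpoints lie on one dense separatrix of an active saddle and move with it.

A *tower* is a maximal parallel family of periodic orbits of an interval exchange.

**Lemma 10.** The region $W$ persists for all nearby pairs. The first return map to $I$ is an interval exchange $T_\theta$ that depends only on $\theta$ and has fixed combinatorics. It has the following properties.

- Its translation lengths are $\langle H,v_a\rangle$ for fixed $v_a\in\mathbb Z^3$.
- Under (A), each active saddle gives two break points of the form $h_i+\langle H,v\rangle$. The other break points do not depend on $t$.
- Under (B), all break points and endpoints have the form $h_i+\langle H,v\rangle$ with $x_i$ active.

Let $N(\theta)$ be the total width of the towers whose itineraries have $\sum v_a=0$. Then, for a fixed $v\in\mathbb Z^3$,
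$$N=N_++N_-,\qquad N_+-N_-=\chi(\theta):=\sum_jt_j+\langle H,v\rangle.\tag{6}$$

*Proof.* Each loop of $G$ lifts to a closed plane loop through a nondegenerate saddle. Such a loop persists in the plane through the perturbed saddle. Hence $W$ persists.

Follow the separatrices in $W$, and the leaves through the endpoints of $I$, until they first meet $I$. By minimality, these segments cut $\overline W$ into finitely many flow rectangles. The segments are compact and meet $I$ transversally, so the decomposition persists. Under (B), a segment may end at an endpoint of $I$. This happens only along the chosen separatrix, so it also persists.

Height is constant on lifted leaves. This gives the formulas for the translations and the break points.

A saddle of type 2 gives no break point. The leaves on the two sides of its incoming separatrix rejoin after those on one side have gone round the loop. They have the same lattice displacement because the loop is null-homologous. So $T_\theta$ does not depend on the inactive heights.

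Every closed leaf of $W$ meets $I$, so $N=N_++N_-$. Lemma 7 gives the second formula in (6), up to a linear form in the inactive heights. Varying only these heights at the original pair keeps $N=0$. So that linear form is zero. ∎

Let $\theta$ range over a small ball $\mathcal O$, and put $Z=\{N=0\}$. By (6), $Z\subset\ker\chi$. Towers with $\sum v_a=0$ persist, so $Z$ is closed in $\mathcal O$. It contains the parameter of the original pair.

Countably many such charts suffice to place every tame chaotic pair over one of the sets $Z$. Indeed, choose the neighbourhoods from a countable base of connected sets. Over each of them there are only finitely many possible persistent regions $W$.

**Proposition 11.** If $r\ge4$, then $\dim_HZ\le\dim V-1-\eta$.

*Proof.* Use choice (A), and apply Proposition 5 with $y=(H,t_5,\dots,t_r)$. Condition (b) follows from (6).

For (a), fix $y$. Take one representative of each primitive cyclic itinerary with $\sum v_a=0$. Put Lebesgue measure on its starting height. The points of the resulting formal orbit do not depend on $t$. Each break point depends on at most one $t_j$. So the formal orbit is an actual orbit for a box of values of $t$.

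Changing $t_j$ by $u$ moves either two break points by $|u|$ or four break points by $|u|/2$. Only the orbits that meet the swept intervals are destroyed. This proves (1).

For (c), note that the number of towers is bounded by the number of exchanged intervals. So some tower counted by $N$ has width $w\ge cN$ and period $O(1/w)$. A change of size $u$ in $\theta$ moves its points by $O(u/w)$. Its middle third survives when $u\le c'w^2$. This proves (c). ∎

*Proof of Theorem 1.* Here $r=2g-2\ge4$ in every chart. By Proposition 11 and Lemma 6, the tame chaotic pairs are $\kappa$-small for every $\kappa<1+\eta$. So are the non-tame pairs. ∎

## 5. Even functions

Proposition 11 also covers the even case, unless $\sigma U=U$ and $g\in\{3,4\}$. Assume that we are in this remaining situation. Then $\dim V=g+2$.

Use choice (B). All the data of $T_\theta$ are then rational linear forms in $\theta$. They define $T_\theta$ on the whole convex cone $\mathcal C$ where the exchanged intervals have positive length. Write $L(\theta)=|I|$.

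The integrals of $\omega$ along paths in $\overline W$ between active saddles determine $\theta$. Indeed, loops determine $H$ because the rank is $3$, and paths from $x_i$ to $\sigma x_i$ then determine $2h_i$. These integrals are integer combinations of the lengths of the exchanged intervals. Hence the sets $\mathcal C\cap\{L\le K\}$ are bounded.

Let $\nu\in V$ have $H$-component $0$ and all $t_j=1/r$. Then $\chi(\nu)=1$. Along $\nu$ the translations are constant, and all break points move at speed $1/k$. Therefore:

> **(P)** Under a move by $u\nu$ within $\mathcal C$, a tower of width $w>2|u|/k$ keeps its itinerary and has width at least $w-2|u|/k$.

Let $Z^*$ be the set of $\theta\in\mathcal O\cap\ker\chi$ with the following two properties.

- Every rational linear form vanishing at $\theta$ is a multiple of $\chi$.
- The map $T_\theta$ has no periodic orbit, even when its branches are extended to closed intervals.

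By Proposition 9, each tame chaotic pair with this region $W$ has its parameter in $Z^*$.

At a point with the first property, a periodic orbit of the closed branches persists within $\ker\chi$. This is because each of its defining inequalities is either strict or an identity on $\ker\chi$. So the closure of $Z^*$ in $\mathcal O$ differs from $Z^*$ by a null subset of $\ker\chi$. By Lemma 6 with $\kappa=1$, Theorem 2 follows from the next statement.

**Proposition 12.** The set $Z^*$ has measure zero in $\ker\chi$.

*Proof.* Take $\theta\in Z^*$ and realize it by a nearby even pair $(f,H)$. A forward orbit in $W$, continued through saddles, never closes up. So every point of $W$ lies in an unbounded component of its plane section.

For all but countably many $\delta$, the coordinates of $\theta+\delta\nu$ are rationally independent. Call such $\delta$ *regular*. We consider only small $\delta$.

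**Step 1: all leaves close up.** Choose an even function $\psi>0$ with $\psi(x_i)=|\lambda_i|/k$ at the active saddles. By (4) and the inverse function theorem, $\theta+\delta\nu$ is realized by an even function
$$f_\delta=f-\delta\psi+O(\delta^2).$$
For regular $\delta$, choose the inactive heights so that $(f_\delta,H)$ has no relation. On $M_\delta=\{f_\delta=0\}$ the function $f$ has the sign of $\delta$. In particular, $M_\delta$ is disjoint from $M$.

Suppose that $M_\delta$ has a minimal component $U'$. By Lemma 7, it has no end at an isolated saddle. By (5), it has genus one. It has rank two, since otherwise its leaves would be closed. So $[\Sigma(U')]\ne0$.

The caps of $U'$ cannot meet unbounded components of the sections of $M$. Hence $\Sigma(U')$ misses $W$. Since $W$ has rank three, this forces $[\Sigma(U')]=0$, a contradiction.

Thus each active saddle of $M_\delta$ lies on a figure eight. Let $W_\delta$ be the continuation of $W$, and collapse its ends of type 2 to regular points. The $2g-2$ figure eights cut the resulting surface into $3g-3$ cylinders. These cylinders are the towers of $T_{\theta+\delta\nu}$.

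**Step 2: few cylinders are symmetric.** Take $\delta>0>\delta'$, both regular. Every closed leaf of $W_\delta$ or $W_{\delta'}$ crosses the transversal. There the gradient of $f$ along the plane is nonzero. A short arc in the plane therefore joins the leaf to $W$ without meeting $M_\delta\cup M_{\delta'}$ again. From $W$ one can continue to infinity inside $M$.

It follows that no two of these lifted leaves are nested. Also, all closed leaves of $W_\delta$ have $M$ on their outer side, so they have the same orientation. The same holds for $W_{\delta'}$. By (6), $N=|\chi|$ at both parameters.

The middle leaf of a $\sigma$-invariant cylinder lifts to a centrally symmetric curve. This curve encloses its centre, which projects to one of the eight fixed points of $\sigma$. Since the leaves are not nested, $W_\delta$ and $W_{\delta'}$ together have at most eight invariant cylinders.

So for at least one sign, there are at most four invariant cylinders for all regular $\delta$ of that sign. We treat the points $\theta$ for which this sign is positive. For the others, replace $(\chi,\nu)$ by $(-\chi,-\nu)$.

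**Step 3: simplicial cells.** Let $\delta>0$ be regular. Each cylinder width is the value of a unique rational linear form on $V$. Every rational linear identity at $\theta+\delta\nu$ holds on all of $V$.

Let $\xi_j$ be the total width of the $j$th $\sigma$-orbit of cylinders. Integrals of $\omega$ between active saddles are integer combinations of widths, so the $\xi_j$ span $V^*$. Their number is at most
$$\left\lfloor\frac{(3g-3)+4}{2}\right\rfloor=g+2.$$
Hence they form a basis. When $g=3$, there are four invariant cylinders and one pair.

Call the cone $\{\xi_j>0\text{ for all }j\}$ a *cell*. The tiling of $I$ by towers is described by linear identities, so it remains valid throughout the cell. Thus the cell lies in $\mathcal C$, and on it
$$N=\chi=\sum\xi_j,\qquad L=\sum q_j\xi_j,$$
where $q_j$ is the mean period of the towers in the $j$th orbit. There are countably many cells. Distinct cells are disjoint, because the towers at a point with independent coordinates determine its cell.

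**Step 4: a finite integral.** In each cell select an index $j$. If $g=4$, take one with $q_j$ smallest. If $g=3$, take one with $q_j$ smallest among the invariant cylinders. Let $P_K$ be the union over all cells of the sets
$$\{L\le K,\ q_j\chi\le K\}.$$

In each cell apply the linear map $\xi_j\mapsto\xi_j+5\chi$, keeping the other coordinates fixed. It maps the cell into itself, has Jacobian $6$, and multiplies $\chi$ by $6$. So it preserves the measure $d\theta/\chi$. On the image $P'_K$ of $P_K$ we have $L\le6K$ and $\xi_j\ge\frac56\chi$.

Take two points of $P'_K$ on a line parallel to $\nu$, with values $a>b$ of $\chi$. At the first point there is a tower of width at least $\frac56a$ if $g=3$, and at least $\frac5{12}a$ if $g=4$. By (P), it loses at most $a/2$ or $a/3$, respectively, on the way to the second point. There $N=b$, so $b\ge a/12$.

Thus $\int d\chi/\chi\le\log12$ over the part of each such line in $P'_K$. The set $P'_K$ is bounded, so
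$$\int_{P_K}\frac{d\theta}{\chi}=\int_{P'_K}\frac{d\theta}{\chi}<\infty.$$
By Fubini's theorem, for almost every $\theta\in\ker\chi$ and every integer $K$,
$$\int_{\{\delta>0\,:\ \theta+\delta\nu\in P_K\}}\frac{d\delta}{\delta}<\infty.\tag{7}$$

**Step 5: (7) fails at our point $\theta$.** If $g=4$, then $q_j\chi\le L$ in every cell. So for large $K$, all small regular $\delta>0$ belong to the set in (7), and the integral diverges.

Let $g=3$. At each figure eight, one cylinder, the *waist*, runs along both loops. Two distinct cylinders, the *legs*, run along one loop each. The period of the waist is the sum of the periods of the legs, up to a bounded error from the endpoints of $I$.

As $\delta$ grows, each saddle changes $N$ at rate $\frac14$ if its legs widen, and at rate $-\frac14$ otherwise. The total rate is $1$. So the legs widen at all four saddles.

Let $w(\delta)$ be the largest width of a tower of $T_{\theta+\delta\nu}$. By (P), $w$ is Lipschitz, and $w(0)=0$. For regular $\delta$, a widest cylinder $Q$ has width at least $\delta/6$. Its period is therefore at most $6L/\delta$. For large $K$ there are three cases.

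- If $Q$ is invariant, then $\theta+\delta\nu\in P_K$.
- Suppose that $Q$ is not invariant and is the waist at some saddle. The legs there cannot be $Q$ and $\sigma Q$. Otherwise both ends of $Q$ would be at that saddle, and so both ends of $\sigma Q$ would be at its mirror image. Hence one leg is invariant and has period $O(1/\delta)$. Again $\theta+\delta\nu\in P_K$.
- Otherwise $Q$ belongs to the pair and is a leg at both ends. Then $w'(\delta)=\frac12$.

Suppose that (7) holds. Then the set in (7) has density zero at $0$. So the third case has density one, and $w(\delta)\sim\delta/2$.

Choose $\delta_n\downarrow0$ in the third case with $\delta_{n+1}/\delta_n\to1$. At $\delta_n$, two towers have width asymptotic to $\delta_n/2$, and the others have width $o(\delta_n)$. By (P), the two wide towers keep the same itineraries for all large $n$.

In the limit we obtain a periodic orbit of the closed branches of $T_\theta$. This contradicts $\theta\in Z^*$. So (7) fails at $\theta$, and by Step 4 such points form a null set. ∎

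This completes the proof of Theorem 2.
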